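\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tent}{Tent}

\begin{document}

\title{Optimal Complexity Meshing with Convex Hexahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a polyhedron with convex quadrilateral faces has a mesh of
convex, flat-faced hexahedra, with no subdivision of its boundary, whenever
it has a mesh of topological cubes. For a ball, this requires only that the
number $n$ of faces be even. Our meshes have $O(n)$ cells for star-shaped
polyhedra and $O(n^2)$ in general, and for every meshable input the smallest
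mesh is within a constant factor of the smallest tetrahedralization. In four
or more dimensions, topological meshability no longer implies geometric
meshability.
\end{abstract}

\section{Introduction}

In constrained hexahedral mesh generation, one is given a polyhedron bounded
by $n$ quadrilaterals and must fill it with combinatorial cubes that meet
face to face. New vertices may be placed in the interior, but the boundary
may not be changed. The problem has a \emph{topological} version, in which the
cubes may be curved, and a \emph{geometric} version, in which they must be
convex polytopes.

The topological version is well understood. Thurston~\cite{Thu} and
Mitchell~\cite{Mit} proved that a ball can be meshed exactly when $n$ is even,
and Eppstein~\cite{Epp} proved that $O(n)$ cubes then suffice.
Erickson~\cite{Eri} characterized the meshable domains of every topological
type. For balls, the best explicit bound that we know of is $78n$, due to
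Verhetsel, Pellerin, and Remacle~\cite{VPR} and improving on a construction of
Carbonera and Shepherd~\cite{CS}. None of these results provides cells with
planar faces.

The geometric version has remained open even for convex polyhedra, including
the eight-sided tetragonal trapezohedron and Schneiders' sixteen-sided pyramid
(see~\cite{Epp,SZ,VPR}). Eppstein outlined a reduction to finitely many
combinatorial cases that would give $O(n^2)$ cells. He asked whether these
cases can be meshed, whether the bound could then be lowered to $O(n+r^2)$ for
polyhedra with $r$ reflex edges, and whether some polyhedron has a topological
mesh but no geometric one. Bern, Eppstein, and Erickson~\cite{BEE} reduced the
existence question for balls to a family of ten-sided polyhedra, the warped
bicuboids, which they suspected could not all be meshed.

In this paper we solve the geometric problem. We have three main results.
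First, every star-shaped polyhedron with an even number $n$ of convex
quadrilateral faces has a geometric mesh with fewer than $1111n$ cells
(Theorem~\ref{thm:star}). By Steinitz's theorem, this contains Eppstein's
linear bound for topological meshes. Second, a polyhedron of any genus, with
any number of boundary components, has a geometric mesh if and only if it has
a topological one. The number of cells needed is within a constant factor of
the number of tetrahedra needed when the faces \emph{may} be subdivided
(Theorem~\ref{thm:main}). In particular it is $O(n+r^2)$, where $r$ counts the
edges that are not strictly convex, and $\Theta(n^2)$ in the worst case
(Theorem~\ref{thm:size}). This answers the three questions above, and shows
that all bicuboids can be meshed. Third, the equivalence between the two
versions fails in every dimension greater than three
(Theorem~\ref{thm:high}).

Our method rests on the fact that a convex polytope is easy to mesh if we give
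up control of one facet. If two polytopes are projective mirror images across
a common facet, their uncontrolled facets can be made to agree. We show how to
cut a polyhedron into such mirror pairs and a few single hexahedra. The
resulting constants are large and the cells may be badly shaped, so our results
concern existence and asymptotic size rather than practical meshing.

\section{Statement of the problem}\label{sec:defs}

A \emph{cuboid} is a convex polytope combinatorially equivalent to a cube of
some dimension. \emph{Quadrilaterals} and \emph{hexahedra} are cuboids of
dimensions two and three; thus quadrilaterals are always planar and strictly
convex. A \emph{complex} is a finite family of convex polytopes, closed under
taking faces, any two of which meet in a common (possibly empty) face. A
\emph{geometric mesh} of a set, or simply a \emph{mesh}, is a complex of
cuboids whose union is that set. A \emph{topological mesh} is defined in the
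same way, with homeomorphic images of cubes as its cells.

Our input is a \emph{polyhedron} $P$, by which we mean a compact connected
three-dimensional submanifold of $\R^3$, together with a mesh $Q$ of
$\partial P$. The $n$ quadrilaterals of $Q$ are the \emph{faces} of $P$.
Adjacent faces may be coplanar. We seek a mesh of $P$ that \emph{extends} $Q$,
meaning that its cells in $\partial P$ are exactly those of $Q$.

We use two elementary facts throughout. The first is that cutting the apex off
a pyramid over a cuboid, by a hyperplane that misses the base, leaves a cuboid.
The second is that a partition of a manifold into convex polytopes is a
complex, provided that each facet of each polytope either lies in the boundary
or is a facet of another of the polytopes. Indeed, the polytopes containing a
point $x$ are then connected through common facets containing $x$, so the
smallest face containing $x$ is the same in all of them.

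It will be convenient to use homogeneous coordinates. A \emph{lift} of a point
$p\in\R^d$ is a positive multiple of the \emph{standard lift}
$(p,1)\in\R^{d+1}$. We write $[X,Y,\ldots]$ for the convex hull of the points
with lifts $X,Y,\ldots$. Suppose that a linear map is injective on the span of
the lifts of a polytope $K$, and takes lifts of the vertices of $K$ to lifts of
the vertices of a polytope $\bar K$, bijectively. It then induces a
\emph{projective equivalence} $K\to\bar K$, which takes meshes to meshes. If
$A,B,C,D$ are lifts of the vertices of a quadrilateral in cyclic order, the
crossing of the diagonals gives a linear dependence
\begin{equation}\label{eq:rel}
aA+cC=bB+dD,\qquad a,b,c,d>0,
\end{equation}
unique up to a common factor. We call it the \emph{relation} of the
quadrilateral.

Finally, we fix two meshes of a triangle $[X,Y,Z]$. Both depend on the lifts,
and not only on the triangle.
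\begin{itemize}
\item The pattern $\Pi_3(X,Y,Z)$ has three quadrilaterals. It splits the sides
at $X+Y$, $Y+Z$, and $Z+X$, and joins these points to $X+Y+Z$.
\item The pattern $\Pi_5(X,Y;Z)$ has five quadrilaterals, and splits only the
side $[X,Y]$. Its boundary vertices $X$, $X+Y$, $Y$, $Z$ are joined,
respectively, to the vertices
\[
3X+Y+2Z,\quad 5X+5Y+2Z,\quad X+3Y+2Z,\quad X+Y+4Z
\]
of an inner quadrilateral. It is symmetric in $X$ and $Y$.
\end{itemize}
Both patterns commute with linear maps of the lifts, so convexity need only be
checked in one instance. For $\Pi_5$, take standard lifts of $(-6,0)$, $(6,0)$,
$(0,6)$; the inner vertices are then $(-2,2)$, $(0,1)$, $(2,2)$, $(0,4)$.

\section{Eppstein and Erickson}

We begin with the topological results, some of whose ideas we will reuse.

Eppstein~\cite{Epp} lines the boundary with a layer of buffer cells, and fills
the rest of the domain with subdivided tetrahedra. He splits edges of the
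buffer layer according to a two-coloring of the vertices of $Q$, so that each
wall between buffer cells has an even number of sides. A system of paths in the
dual graph then tells him how to mesh the walls so that each buffer cell has an
even number of faces. Erickson~\cite{Eri} replaces the two-coloring by a
homological argument, and obtains the following characterization. Call $(P,Q)$
\emph{even} if $n$ is even, and every set of edges of $Q$ that is a boundary in
$P$, with $\Z_2$ coefficients, has even cardinality. When $P$ is a ball, the
graph of $Q$ is bipartite and the second condition is automatic.

\begin{theorem}[Erickson]
The mesh $Q$ extends to a topological mesh of $P$ if and only if $(P,Q)$ is
even.
\end{theorem}

Both constructions end by applying the theorem of Thurston and Mitchell to
cells of bounded complexity. This is the step that has lacked a geometric
counterpart. Each combinatorial type of cell has a continuum of shapes, and a
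mesh for one shape cannot simply be perturbed to fit another, because every
interior face imposes a coplanarity constraint.

Geometric meshes are known in the presence of symmetry. Generalizing the Hexhoop
templates of Yamakawa and Shimada~\cite{YS}, Schwartz and Ziegler~\cite{SZ} mesh
polytopes whose boundary meshes have a suitable hyperplane of symmetry.
Lemmas~\ref{lem:free} and~\ref{lem:mirror} below are a variant of their idea,
which we prove in the form we need. The new ingredient is the reduction of an
arbitrary input to symmetric ones.

\section{Meshing by reflection}

We first mesh a convex polytope with one uncontrolled facet. We will need this
in dimension four as well as three.

\begin{lemma}\label{lem:free}
Let $F$ be a facet of a convex $d$-polytope $K$, with $d\ge3$, and let $\cB$ be
a mesh of the union of the other facets. Suppose that $\cB$ has $m$ cells of
dimension $d-1$, and that $k$ of its cells of dimension $d-2$ lie in
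$\partial F$. Then $K$ has a mesh that contains $\cB$ and has $2m+5k$ cells of
dimension $d$. Its combinatorial type depends only on that of $\cB$.
\end{lemma}

\begin{proof}
Choose a point $w$ strictly outside the hyperplane of $F$ and strictly inside
the hyperplanes of all other facets. Let $x\mapsto x'$ be a homothety that
shrinks $K$ toward an interior point, with ratio so close to $1$ that $w$ has
the same position with respect to the facets of the image $K'$. For $x\in K$,
let $x''$ be the point where the segment $x'w$ crosses the hyperplane of $F$.
Both $x'$ and $w$ are strictly inside the other facet hyperplanes of $K$, so
$x''$ is in the relative interior of $F$.

For each $(d-1)$-cell $q$ of $\cB$, form the cells $\conv(q\cup q')$ and
$\conv(q'\cup q'')$. These are truncated pyramids, and hence cuboids. Those of
the first kind fill all of $K$ except $K'\cup\conv(F\cup F')$. Those of the
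second kind fill $K'\cup\conv(F'\cup F'')$, because the pyramids with apex $w$
and bases $q'$ fill $\conv(K'\cup\{w\})=K'\cup\conv(F'\cup\{w\})$.

It remains to fill the closure of
$\conv(F\cup F')\setminus\conv(F'\cup F'')$. On $F$, both $x\mapsto x'$ and
$x\mapsto x''$ are homotheties of positive ratio. The sections of the two convex
hulls parallel to $F$ are therefore the homothetic polytopes $(1-s)F+sF'$ and
$(1-s)F''+sF'$. For $0\le s<1$ the second lies in the relative interior of the
first, and the segments between corresponding boundary points sweep the region
between them exactly once. So the set to be filled is the disjoint union of the
triangles $xx'x''$, for $x\in\partial F$.

Let $e$ be one of the $k$ cells in $\partial F$, and consider the union of the
triangles with $x\in e$. Projection parallel to $e$ maps this set onto a
nondegenerate triangle, whose corners are the images of $e$, $e'$, and $e''$.
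The fiber over the point with barycentric coordinates $(s,s',s'')$ is
$\{sx+s'x'+s''x'':x\in e\}$. This is a scaled and translated copy of $e$, whose
position and positive scale factor depend affinely on the point. The preimage
of a quadrilateral in the triangle is thus a convex polytope combinatorially
equivalent to $e\times[0,1]^2$. Mesh the triangle by $\Pi_5$, using standard
lifts and splitting the side from $e$ to $e''$, and take the five preimages.

These cuboids agree for adjacent cells $e$, as they induce the same pattern on
every triangle $xx'x''$. They leave $\conv(e\cup e')$ and $\conv(e'\cup e'')$
unsubdivided, so they also agree with the first $2m$ cells. Their remaining
facets lie in $F$.
\end{proof}

\begin{lemma}\label{lem:mirror}
Let $K,F,\cB,m,k$ be as in Lemma~\ref{lem:free}. Let $\bar K$ be a polytope that
meets $K$ exactly in the common facet $F$, and let $g:K\to\bar K$ be a projective
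equivalence fixing $F$ pointwise. Then $K\cup\bar K$ has a mesh with boundary
$\cB\cup g(\cB)$, and with $2m+5k$ cells in each of the two polytopes.
\end{lemma}

\begin{proof}
Mesh $K$ by Lemma~\ref{lem:free}, and give $\bar K$ the image of this mesh under
$g$. The two meshes coincide on $F$.
\end{proof}

We call $g$ a \emph{mirror map}. The difficulty in using mirror maps is that the
patterns on the triangles depend on lifts, and different mirror pairs require
different lifts of the same vertex. The next lemma lets us change lifts.

Let $V=(V_1,\ldots,V_{2j})$ be a cyclic sequence of lifts, with $j\ge2$, colored
alternately black and white, and let $O$ be another lift. We write $\Tent(O;V)$
for the mesh of the triangles $[O,V_i,V_{i+1}]$ that uses $\Pi_5(O,X;W)$ for each
edge of the cycle, where $X$ is the black end of the edge and $W$ the white end.
Thus the edges from $O$ to black vertices are split. The edges from $O$ to white
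vertices and the edges of the cycle are not.

\begin{lemma}\label{lem:ring}
Suppose that the $2j$ tetrahedra $[O,O',V_i,V_{i+1}]$ form a complex, a ring
around the edge $[O,O']$. Let each $V_i'$ be a positive multiple of $V_i$, and
suppose that either
\begin{enumerate}
\item[(a)] $V_i'=V_i$ at all black vertices, or
\item[(b)] $V_i'=V_i$ at all white vertices.
\end{enumerate}
Then the ring has a mesh with boundary $\Tent(O;V)\cup\Tent(O';V')$. It has $46$
hexahedra per tetrahedron in case (a), and $60$ in case (b).
\end{lemma}

\begin{proof}
(a) Pair the two tetrahedra at each white vertex $W$. If $X$ and $Y$ are the
neighbors of $W$, the linear map that fixes $O,O',W$ and sends $X$ to $Y$ is a
mirror map across $[O,O',W]$. Mesh the other facets of $[O,O',W,X]$ by
\[
\Pi_5(O,X;W),\qquad \Pi_5(O',X;W'),\qquad \Pi_3(O,O',X).
\]
These patterns agree on their common edges. The mirror map fixes $W'$, so it
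takes them to the same three patterns with $Y$ in place of $X$. Apply
Lemma~\ref{lem:mirror}, with $m=13$ and $k=4$. The two pairs that meet at a black
vertex $X$ both use $\Pi_3(O,O',X)$ on their common triangle.

(b) Pair the two tetrahedra at each black vertex $X$. If $W$ and $Z$ are the
neighbors of $X$, use the mirror map that fixes $O,O',X$ and sends $W$ to $Z$,
with the patterns
\[
\Pi_5(O,X;W),\qquad \Pi_5(O',X';W),\qquad \Pi_5(O,O';W).
\]
None of their common edges is split. The map fixes $X'$, so it takes them to the
same patterns with $Z$ in place of $W$. Apply Lemma~\ref{lem:mirror}, with $m=15$
and $k=6$. The two pairs that meet at a white vertex $W$ both use
$\Pi_5(O,O';W)$.
\end{proof}

\section{Linear-complexity geometric meshes}

Call $P$ \emph{star-shaped} if it has an interior point, in the plane of no face,
such that every ray from that point meets $\partial P$ exactly once. Let $O$ be a
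lift of this point. The pyramids with apex $O$ over the faces form a complex
filling $P$. The boundary is a sphere, so its graph is bipartite. Every convex
polyhedron is star-shaped.

Call two adjacent quadrilaterals $[A,B,C,D]$ and $[A,B,\bar C,\bar D]$
\emph{twins} if their relations can be scaled to have the same coefficient of $A$
and the same coefficient of $B$:
\begin{equation}\label{eq:twins}
aA+cC=bB+dD,\qquad aA+\bar c\bar C=bB+\bar d\bar D.
\end{equation}
This condition does not depend on the lifts. It says that the lines through the
common edge and the two opposite edges are concurrent or parallel.

For a star-shaped polyhedron with $n$ even, we proceed as follows.
\begin{enumerate}
\item We partition the faces into $n/2$ adjacent pairs (Lemma~\ref{lem:match}).
\item We place one hexahedron on one face of each pair. We choose it so that the
unfilled region is still star-shaped from $O$, and its $3n$ faces fall into pairs
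of twins (Lemma~\ref{lem:cap}).
\item We color the vertices of this region black and white, choose a lift of
each, and cut the region into pyramids with apex $O$. Each pair of twins is
bounded by a six-cycle $V$, over which we place $\Tent(O;V)$.
\item We mesh the two pyramids enclosed by each pair of twins and its tent
(Lemma~\ref{lem:twins}).
\end{enumerate}

The first step is a standard consequence of Tutte's theorem. Matchings of this
kind were also considered by Carbonera and Shepherd~\cite{CSm}.

\begin{lemma}\label{lem:match}
If a mesh of a sphere has an even number of quadrilaterals, its dual graph has a
perfect matching.
\end{lemma}

\begin{proof}
The edges that separate a nonempty proper set of faces from the other faces form
a nonempty subgraph with even degrees. This subgraph contains a cycle, which has
length at least four because the graph is simple and bipartite. So every edge cut
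of the dual graph has at least four edges. The dual graph is four-regular, so
deleting $s\ge1$ of its vertices leaves at most $s$ components. It is also
connected and of even order. Hence, for every $s\ge0$, deleting $s$ vertices
leaves at most $s$ components of odd order. This is Tutte's criterion~\cite{Tut}
for a perfect matching.
\end{proof}

\begin{lemma}\label{lem:cap}
Let $f$ and $\bar f$ be adjacent faces. The pyramid over $f$ with apex $O$ can be
partitioned into a hexahedron having $f$ as a face, and five pyramids with apex
$O$ over its other faces, so that these five faces and $\bar f$ form three pairs
of twins.
\end{lemma}

\begin{proof}
Write $f=[A,B,C,D]$, where $[A,B]$ is the common edge, and choose the lifts so
that $A+C=B+D$. Let $a$ and $b$ be the coefficients of $A$ and $B$ in the relation
of $\bar f$. The vector $Z=O+A+C$ is a lift of an interior point of the pyramid.
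Put
\[
A^*=A+bZ,\quad B^*=B+aZ,\quad C^*=C+aZ,\quad D^*=D+bZ.
\]
These points lie inside the four lateral edges of the pyramid $[Z,A,B,C,D]$, and
they are coplanar because $A^*+C^*=B^*+D^*$. Together with $f$ they therefore
span a hexahedron $H$. The relations of its five new faces exhibit the twins:
\begin{itemize}
\item The face with relation $aA+bB^*=bB+aA^*$ is a twin of $\bar f$ across
$[A,B]$.
\item The faces with relations $C+B^*=C^*+B$ and
$C+\frac abD^*=C^*+\frac abD$ are twins across $[C,C^*]$.
\item The faces with relations $A^*+D=D^*+A$ and $A^*+C^*=D^*+B^*$ are twins
across $[A^*,D^*]$.
\end{itemize}
Consider a linear functional that vanishes on one of the five new faces and is
positive on the rest of $H$. It is positive at $A+C$ and nonpositive at $Z$, so it
is negative at $O=Z-(A+C)$. Thus $O$ is strictly outside the planes of all five
faces. The convex hull of $H$ and $O$, which is the original pyramid, is therefore
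partitioned as claimed.
\end{proof}

\begin{lemma}\label{lem:twins}
Let $f$ and $\bar f$ be twin faces of a polyhedron that is star-shaped from $O$.
Let $V$ consist of arbitrary lifts of the six-cycle bounding $f\cup\bar f$, colored
alternately. Then the union of the pyramids over $f$ and $\bar f$ with apex $O$ has
a mesh of $740$ hexahedra, whose boundary consists of $f$, $\bar f$, and
$\Tent(O;V)$.
\end{lemma}

\begin{proof}
In the notation of~\eqref{eq:twins}, let $V=(A,D,C,B,\bar C,\bar D)$, and put
\[
V''=(aA,\,dD,\,cC,\,bB,\,\bar c\bar C,\,\bar d\bar D).
\]
Let $V'$ agree with $V$ at black vertices and with $V''$ at white vertices.

The point $O'=O+A+B$ lies inside the triangle $[O,A,B]$ common to the two pyramids.
Coning from $O'$ divides each pyramid into three tetrahedra and a smaller pyramid
with apex $O'$. The six tetrahedra form a ring around $[O,O']$. Repeat this with
$O''=O'+A+B$, to obtain a second ring around $[O',O'']$ and two pyramids with apex
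$O''$. Lemma~\ref{lem:ring}(a) meshes the first ring between $\Tent(O;V)$ and
$\Tent(O';V')$. Lemma~\ref{lem:ring}(b) meshes the second between $\Tent(O';V')$ and
$\Tent(O'';V'')$.

The linear map that fixes $O'',A,B$ and sends $cC$ to $\bar c\bar C$ also sends $dD$
to $\bar d\bar D$, by~\eqref{eq:twins}. It is thus a mirror map between the two
remaining pyramids. It respects the colors and the lifts in $V''$, so it takes $f$
and one half of $\Tent(O'';V'')$ to $\bar f$ and the other half.
Lemma~\ref{lem:mirror} applies with $m=16$ and $k=4$. The total number of hexahedra
is $6\cdot46+6\cdot60+2\cdot52=740$.
\end{proof}

Together, the four steps give our first main result.

\begin{theorem}\label{thm:star}
If $P$ is star-shaped and its number $n$ of faces is even, then $Q$ extends to a
geometric mesh of $P$ with fewer than $1111n$ hexahedra.
\end{theorem}

\begin{proof}
The hexahedra of step 2 lie in different pyramids, whose lateral triangles they
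leave intact. By Lemma~\ref{lem:cap}, the remaining region is star-shaped from $O$,
so its boundary graph can be two-colored. All the tents of step 3 use the same
coloring and the same lifts, so they agree on their common triangles. The meshes of
step 4 therefore fit together. They do not subdivide the twins, so they also fit $Q$
and the hexahedra of step 2. The number of cells is
$n/2+740\cdot3n/2=2221n/2$.
\end{proof}

For instance, the tetragonal trapezohedron has a mesh of $8884$ convex hexahedra.
By Steinitz's theorem~\cite{Zie}, every topological quadrilateral mesh of the sphere
is isomorphic to the boundary of a convex polytope. So the linear-size topological
meshes of~\cite{Epp} can always be chosen to be realizable with convex cells.

\section{Arbitrary polyhedra}

Let $t=t(P,Q)$ be the least number of tetrahedra in a geometric triangulation of $P$
in which every face of $Q$ is a union of triangles. Steiner points are allowed
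anywhere, including on the boundary. Note that $n\le2t$. We will cut $P$ into $O(t)$
convex pieces, each bounded by a small even number of quadrilaterals, and apply
Theorem~\ref{thm:star} to each piece.

We first move the Steiner points off the boundary. Buffer layers were used for
similar purposes by Bern~\cite{Ber} and Eppstein~\cite{Epp}.

\begin{lemma}\label{lem:buffer}
There is a complex with union $P$ and boundary $Q$ whose three-dimensional cells are
$O(t)$ tetrahedra and one pyramid over each face of $Q$.
\end{lemma}

\begin{proof}
Subdivide $Q$ barycentrically, using the midpoint $m_e$ of each edge $e$ and the
centroid $c_f$ of each face $f$. Overlay this subdivision with the boundary of a
triangulation of size $t$. Each boundary triangle lies in one face of $Q$, so it is
cut into $O(1)$ convex pieces. Cone every two-dimensional cell, and then every
tetrahedron, from a point of its relative interior. This gives a triangulation $\cT$
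of size $O(t)$ whose boundary refines the barycentric subdivision of $Q$.

Let $u:\partial P\to\R^3$ be affine on each barycentric triangle, with the following
values. It is zero at the vertices of $Q$. At $c_f$ it is the inward unit normal of
$f$. At $m_e$ it is the unit vector perpendicular to $e$ that bisects the interior
dihedral angle. Move each boundary vertex $x$ of $\cT$ to $\tilde x=x+\eps u(x)$. For
small $\eps>0$ this gives an isomorphic simplicial complex $\cT_\eps$, whose boundary
subdivides the displaced barycentric triangles.

For each face $f$, form the pyramid $\conv(f,\tilde c_f)$ and the four tetrahedra
$\conv(e,\tilde c_f,\tilde m_e)$, where $e$ is an edge of $f$. For small $\eps$, these
$5n$ \emph{buffer cells} form a complex, for the following reasons.
\begin{itemize}
\item Viewed along $e$, the pyramid occupies an angle $O(\eps)$ next to $f$. The
tetrahedron at $e$ occupies the rest of the angle from $f$ to the bisector, and that
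angle is less than $\pi$. So the two cells meet exactly in $\conv(e,\tilde c_f)$.
\item Under orthogonal projection to the plane of $f$, the tetrahedron at $e$ maps
into the sector with apex $c_f$ spanned by $e$, and $\tilde m_e$ maps to the interior
of this sector. So two tetrahedra of $f$ meet only in their common edge or vertex.
\item For distinct faces $f$ and $\bar f$, take a plane that contains $f\cap\bar f$
and strictly separates the rest of $f$ from the rest of $\bar f$. If the faces share
an edge $e$, take the bisecting plane, which contains $\tilde m_e$. All vertices of
their buffer cells, other than this point and the vertices of $f\cap\bar f$, stay
strictly on their own sides. So these cells meet only in common faces.
\end{itemize}
The union of the five cells of $f$ has a connected interior, which misses
$\partial P$ and adjoins $f$ from the inside. Hence the buffer cells lie in $P$. The
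two-dimensional faces that belong to just one buffer cell are the faces of $Q$ and
the displaced barycentric triangles. Thus $\cT_\eps$ and the part of $P$ outside the
buffer cells are bounded regions with the same boundary modulo two, and so they
coincide.

The complex $\cT_\eps$ subdivides some edges and triangles of the buffer cells, but
no cell of $Q$. Cone each of the triangles $\conv(e,\tilde c_f)$ and
$\conv(e,\tilde m_e)$ from its centroid over its subdivided boundary. Then do the
same for each buffer cell. This creates $O(t)$ tetrahedra and one pyramid over each
face.
\end{proof}

The parity arguments in the next proof are adapted from those of Eppstein and
Erickson.

\begin{theorem}\label{thm:main}
For every polyhedron $P$ with boundary mesh $Q$, the following are equivalent.
\begin{enumerate}
\item[(i)] $Q$ extends to a geometric mesh of $P$.
\item[(ii)] $Q$ extends to a topological mesh of $P$.
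\item[(iii)] $(P,Q)$ is even.
\end{enumerate}
When they hold, the smallest geometric mesh extending $Q$ has $\Theta(t(P,Q))$
hexahedra, with absolute implied constants.
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). In a topological mesh, each cube has six faces and each
interior face lies in two cubes, so $n$ is even. A set of edges that is a boundary in
$P$ is a sum modulo two of boundaries of quadrilaterals, so it has even cardinality.
Thus (ii) implies (iii).

Assume (iii), and let $\cX$ be the complex of Lemma~\ref{lem:buffer}. In the
$\Z_2$-vector space of sets of edges of $\cX$, consider the subspace of sets
contained in $Q$ and the subspace of boundaries. By (iii), cardinality modulo two
vanishes on their intersection. There is therefore a linear functional $\alpha$ that
equals $1$ on each edge of $Q$ and $0$ on each boundary. Split every edge with
$\alpha=0$ at its midpoint. No edge of $Q$ is split, and each triangle of $\cX$ has
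one or three split sides.

Such a triangle has a mesh with an odd number of quadrilaterals, namely $\Pi_5$ or
$\Pi_3$ with standard lifts. It also has a mesh with ten. To obtain it, cut along the
median to a split side. If the other two sides are not split, split the median at its
midpoint. Each half of the triangle now has exactly one split side, and can be meshed
by $\Pi_5$.

Every triangle of $\cX$ lies between two three-dimensional cells, and the resulting
dual graph is connected. Pair up the $n$ pyramids, and join each pair by a path in
this graph. Let $J$ be the set of triangles crossed an odd number of times in total.
Each pyramid has an odd number of triangles in $J$, and each tetrahedron has an even
number. Give the triangles in $J$ their ten-cell meshes, and the others their odd
meshes. Each tetrahedron and each pyramid, counting its base, is now bounded by an
even number of quadrilaterals, at most $40$. These cells are convex, so
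Theorem~\ref{thm:star} meshes each of them with $O(1)$ hexahedra without changing its
boundary. This proves (i), with $O(t)$ hexahedra.

Conversely, barycentric subdivision turns a geometric mesh with $h$ hexahedra into a
triangulation with $48h$ tetrahedra. Hence $h\ge t/48$.
\end{proof}

Bounds for tetrahedralization now transfer to hexahedral meshes. We use two. A
polyhedron with $N$ vertices and $r$ reflex edges can be triangulated with $O(N+r^2)$
tetrahedra; this was proved by Chazelle and Palios~\cite{CP} for balls, and extended
to other topologies by Chazelle and Shouraboura~\cite{CSh}. On the other hand,
Chazelle~\cite{Cha} constructed polyhedral balls with $O(N)$ vertices for which every
partition into convex pieces has size $\Omega(N^2)$. In these two results the faces
may be arbitrary polygons.

\begin{theorem}\label{thm:size}
If $(P,Q)$ is even, and $r$ edges of $Q$ have interior dihedral angle at least $\pi$,
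then $Q$ extends to a geometric mesh with $O(n+r^2)$ hexahedra. In particular $O(n^2)$
hexahedra always suffice. This bound is optimal in the worst case, even for balls.
\end{theorem}

\begin{proof}
Remove from $P$ a very flat pyramid over each of the at most $2r$ faces that have an
edge with dihedral angle exactly $\pi$. What remains has $O(n)$ vertices, $O(r)$
reflex edges, and no coplanar adjacent faces. Triangulate it with $O(n+r^2)$
tetrahedra. Each of its faces is necessarily a union of triangles. Restore the
pyramids, coning first their bases and then their interiors. This shows that
$t=O(n+r^2)$, and Theorem~\ref{thm:main} gives the upper bound.

For the lower bound, triangulate the boundary of Chazelle's polyhedron and apply
$\Pi_3$, with standard lifts, to each triangle. A triangulated sphere has an even
number of triangles, so we get an even number $n=O(N)$ of quadrilaterals. Every
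geometric mesh is a partition into convex pieces, and so has $\Omega(n^2)$ cells.
\end{proof}

If no two adjacent faces are coplanar, $r$ is just the number of reflex edges.

\section{Higher dimensions}

It is natural to ask whether topological and geometric meshability also agree for
domains in $\R^d$ bounded by $(d-1)$-dimensional cuboids. We show that they do not, by
means of a real-valued obstruction.

Consider a geometric mesh of any dimension, with a lift chosen for each vertex.
Identify each $k$-cell combinatorially with the cube $[0,1]^k$, with coordinates
$x_1,\ldots,x_k$. For each $i$ and each $s\in\{0,1\}$, there is a linear functional
$\ell$ on the span of the lifts of the cell that vanishes on the facet $x_i=1-s$ and
is positive at the other vertices. It is unique up to a positive factor. Let
$\varphi_i^s$ be the multilinear function of the coordinates other than $x_i$ that
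equals $\log\ell(V)$ at each vertex of the facet $x_i=s$, where $V$ is the lift of that
vertex. This function is determined up to an additive constant. Define a $3$-form on
the cube by
\[
\omega=\sum_{i=1}^k dx_i\wedge d\varphi_i^0\wedge d\varphi_i^1 .
\]
Replacing $x_i$ by $1-x_i$ negates $dx_i$ and exchanges $\varphi_i^0$ with
$\varphi_i^1$, so $\omega$ does not depend on the identification. For a cellular
$3$-chain $\cY$, let $I(\cY)=\int_{\cY}\omega$.

If $\cY$ is a mesh of an oriented $3$-manifold and $v$ is a vertex, we also define
\[
\kappa_{\cY}(v)=\sum\log(d/b).
\]
The sum is over the quadrilaterals $[A,B,C,D]$ of $\partial\cY$ at $v$, each listed
from $v$ in the order given by the boundary orientation. The numbers $b$ and $d$ are
the coefficients in~\eqref{eq:rel}, so they belong to the successor and the
predecessor of $v$ respectively.

\begin{lemma}\label{lem:inv}
The quantity $I$ has the following properties.
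\begin{enumerate}
\item[(a)] If $\cY$ is the boundary of a $4$-chain in a geometric mesh, then
$I(\cY)=0$, for every choice of lifts.
\item[(b)] A linear isomorphism that takes the chosen lifts of one hexahedron to those
of another preserves $\omega$.
\item[(c)] If $\cY$ is a mesh of an oriented $3$-manifold, then multiplying the lift of
$v$ by $\mu>0$ adds $\frac12\kappa_{\cY}(v)\log\mu$ to $I(\cY)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\omega$ is closed. On a facet where $x_j$ is constant, the $j$th term
vanishes, and the functionals in the other terms restrict to the functionals of that
facet. So the form of a cell restricts to the form of each of its facets, and (a)
follows from Stokes' theorem. Part (b) is immediate from the definition.

For (c), give a hexahedron at $v$ positively oriented coordinates with $v$ at the
origin. Write $V_{000},\ldots,V_{111}$ for its lifts, and $\ell_i$ for the functional
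vanishing on $x_i=0$. The change of lift adds $h\log\mu$ to $\varphi_1^0$, where
$h=(1-x_2)(1-x_3)$, and leaves $\varphi_1^1$ unchanged. The integral of the first term
of $\omega$ therefore increases by $\log\mu$ times
\[
\int_{[0,1]^2}dh\wedge d\varphi_1^1=\oint h\,d\varphi_1^1
=\frac12\log\frac{\ell_1(V_{110})}{\ell_1(V_{101})}.
\]
The other two terms are obtained by permuting the coordinates cyclically. The sum of
the three can be regrouped as
\[
\frac12\log\left(\frac{\ell_1(V_{110})}{\ell_1(V_{100})}\cdot
\frac{\ell_2(V_{010})}{\ell_2(V_{110})}\right)
\]
plus its two cyclic permutations. The face $x_3=0$, with its boundary orientation, is
$[A,B,C,D]=[V_{000},V_{010},V_{110},V_{100}]$. Applying $\ell_1$ and $\ell_2$
to~\eqref{eq:rel} gives $c\,\ell_1(C)=d\,\ell_1(D)$ and $c\,\ell_2(C)=b\,\ell_2(B)$.
The last displayed expression is therefore $\frac12\log(d/b)$, and its permutations are
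the corresponding quantities for the other two faces at $v$. Now sum over the hexahedra
at $v$. Each interior face occurs with both orientations, and its two terms cancel.
\end{proof}

Lemma~\ref{lem:ring} lets us change the white lifts or the black lifts. We obtain a
mesh with $I\ne0$ from the commutator of these two operations.

\begin{theorem}\label{thm:high}
For every $d\ge4$, there is a polyhedral domain in $\R^d$ with a geometric mesh of its
boundary that extends to a topological mesh of the domain, but to no geometric mesh.
For $d=4$ the domain can be taken to be the regular cross-polytope.
\end{theorem}

\begin{proof}
Let $K$ be the cross-polytope in $\R^4$. Let $O_0,O_1,O_2,O_3$ be the standard lifts of
$e_1,e_2,-e_1,-e_2$, and let $A,B,C,D$ be those of $e_3,e_4,-e_3,-e_4$. Color $A,C$
black and $B,D$ white. The sixteen facets of $K$ form four rings, one around each edge
$[O_k,O_{k+1}]$, with indices modulo four. For $\mu>0$, put
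\begin{align*}
V^0&=(A,B,C,D), & V^1&=(A,\mu B,C,D),\\
V^2&=(\mu A,\mu B,C,D), & V^3&=(\mu A,B,C,D).
\end{align*}
Let $\cS_k$ be a mesh of the $k$th ring between $\Tent(O_k;V^k)$ and
$\Tent(O_{k+1};V^{k+1})$, constructed by Lemma~\ref{lem:ring}(a) for $k=0,2$ and by
Lemma~\ref{lem:ring}(b) for $k=1,3$. Together these form a mesh $\cY_\mu$ of
$\partial K$, whose combinatorial type does not depend on $\mu$.

\emph{The mesh $\cY_\mu$ extends topologically.}
For $\mu=1$, we can make the mesh symmetric under the reflection that exchanges $A$
and $C$. In $\cS_0$ and $\cS_2$, this reflection is the mirror map. In $\cS_1$ and
$\cS_3$, we mesh the pair of tetrahedra at $A$ and reflect the result. The hyperplane of
symmetry cuts $K$ into two pyramids over an octahedron, so Lemma~\ref{lem:mirror}
extends $\cY_1$ to a geometric mesh of $K$. The isomorphism from $\cY_1$ to $\cY_\mu$
gives a homeomorphism of $\partial K$, which extends radially to $K$. It carries our
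extension of $\cY_1$ to a topological extension of $\cY_\mu$.

\emph{For $\mu\ne1$, it does not extend geometrically.}
Give the vertices of $K$ their standard lifts. Give every other vertex of a pattern
$\Pi_3$ or $\Pi_5$ on a triangle of $K$ the lift by which it was defined in
Section~\ref{sec:defs}. Choose the remaining lifts to correspond under the mirror maps.
A mirror map fixes the common triangle of its two tetrahedra, so it reverses the
orientation inherited from $\partial K$. By Lemma~\ref{lem:inv}(b), a ring has $I=0$
whenever its mirror maps respect all the chosen lifts.

The mirror maps of $\cS_0$ send $A$ to $C$, and those of $\cS_3$ send $B$ to $D$. Hence
$I(\cS_0)=I(\cS_3)=0$. The mirror maps of $\cS_1$ send $\mu B$ to $D$, so $I(\cS_1)$
would vanish if the lift $B$ were multiplied by $\mu$. Likewise $I(\cS_2)$ would vanish
if the lift $A$ were multiplied by $\mu$. By Lemma~\ref{lem:inv}(c),
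\[
I(\cY_\mu)=-\tfrac12\bigl(\kappa_{\cS_1}(B)+\kappa_{\cS_2}(A)\bigr)\log\mu .
\]

The boundary of a ring consists of two tents. Their patterns over any one edge of the
cycle $ABCD$ are linear images of each other, with opposite orientations. Their
contributions to $\kappa(v)$ would therefore cancel if the corners of each pattern
carried the lifts used to define that pattern. Only the lifts of the neighbors of $v$
matter here. Let $q$ be the quadrilateral of $\Tent(O_2;V^2)$ that contains the edge
$[A,B]$. In $\kappa_{\cS_1}(B)$, the only discrepancy is that $q$ uses $A$ in place of
$\mu A$, which multiplies the coefficient of that vertex by $\mu$. In
$\kappa_{\cS_2}(A)$, the only discrepancy is that $q$ uses $B$ in place of $\mu B$, with
the same effect. Orient $\partial K$ so that $A$ is the predecessor of $B$ when $q$ is
regarded as a face of $\partial\cS_1$. Then $B$ is the predecessor of $A$ when $q$ is
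regarded as a face of $\partial\cS_2$. Hence
$\kappa_{\cS_1}(B)=\kappa_{\cS_2}(A)=\log\mu$, and
\[
I(\cY_\mu)=-(\log\mu)^2\ne0 .
\]
By Lemma~\ref{lem:inv}(a), $\cY_\mu$ is not a boundary in any geometric mesh.

\emph{Larger dimensions.}
Given a domain in $\R^d$, translate it into the halfspace $y_1>0$. Replace each cell $H$
of its boundary mesh by the four cuboids
\[
\{(y_1u,\,y_2,\ldots,y_d):y\in H,\ u\in\sigma\}\subset\R^{d+1},
\]
where $\sigma$ ranges over the sides of the square $[-1,1]^2$. These cuboids bound a
domain homeomorphic to the product of the old one with a circle, and taking products
gives it a topological mesh. Fixing $u$ at a corner of the square gives an affine copy
of the old domain, whose boundary mesh is a subcomplex of the new boundary mesh. So,
after any number of these steps starting from $K$, the boundary mesh contains an affine
copy of $\cY_\mu$ that is null-homologous in the domain. This copy would be a cellular
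boundary in any geometric extension, which is impossible.
\end{proof}

\section{Conclusions}

In three dimensions, requiring convex cells creates no obstruction to hexahedral meshing
beyond the topological ones, and the number of cells needed is determined up to a
constant factor by the complexity of tetrahedralization. In higher dimensions there is
a further obstruction, which depends on the positions of the vertices. We leave several
questions unanswered.

\begin{itemize}
\item How far can the constant in Theorem~\ref{thm:star} be lowered? It is much larger
than the constant $78$ known for topological meshes. What is the smallest geometric mesh
of the tetragonal trapezohedron?

\item Can the construction be modified to give useful bounds on the angles or aspect
ratios of the cells?

\item Which meshes of the boundary of a convex four-dimensional polytope extend
geometrically? What invariants are needed besides $I$ and the topological ones?

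\item Our examples for $d\ge5$ are not balls. Are there convex examples in these
dimensions?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Ber}
M. Bern. Compatible tetrahedralizations.
\emph{Proc. 9th ACM Symp. Computational Geometry}, 1993, 281--288.

\bibitem{BEE}
M. Bern, D. Eppstein, and J. Erickson. Flipping cubical meshes.
\emph{Engineering with Computers} 18 (2002), 173--187. arXiv:cs/0108020.

\bibitem{CSm}
C. D. Carbonera and J. F. Shepherd. On the existence of a perfect matching for
4-regular graphs derived from quadrilateral meshes.
Technical report, SCI Institute, University of Utah, 2006.

\bibitem{CS}
C. D. Carbonera and J. F. Shepherd. A constructive approach to constrained hexahedral
mesh generation. \emph{Engineering with Computers} 26 (2010), 341--350.

\bibitem{Cha}
B. Chazelle. Convex partitions of polyhedra: a lower bound and worst-case optimal
algorithm. \emph{SIAM J. Comput.} 13 (1984), 488--507.

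\bibitem{CP}
B. Chazelle and L. Palios. Triangulating a nonconvex polytope.
\emph{Discrete Comput. Geom.} 5 (1990), 505--526.

\bibitem{CSh}
B. Chazelle and N. Shouraboura. Bounds on the size of tetrahedralizations.
\emph{Discrete Comput. Geom.} 14 (1995), 429--444.

\bibitem{Epp}
D. Eppstein. Linear complexity hexahedral mesh generation.
\emph{Comput. Geom.} 12 (1999), 3--16. arXiv:cs/9809109.

\bibitem{Eri}
J. Erickson. Efficiently hex-meshing things with topology.
\emph{Discrete Comput. Geom.} 52 (2014), 427--449.

\bibitem{Mit}
S. A. Mitchell. A characterization of the quadrilateral meshes of a surface which admit
a compatible hexahedral mesh of the enclosed volume.
\emph{Proc. 13th STACS}, Lecture Notes in Computer Science 1046, 1996, 465--476.

\bibitem{SZ}
A. Schwartz and G. M. Ziegler. Construction techniques for cubical complexes, odd
cubical 4-polytopes, and prescribed dual manifolds.
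\emph{Experiment. Math.} 13 (2004), 385--413. arXiv:math/0310269.

\bibitem{Thu}
W. P. Thurston. Hexahedral decomposition of polyhedra.
Posting to sci.math, 25 October 1993.

\bibitem{Tut}
W. T. Tutte. The factorization of linear graphs.
\emph{J. London Math. Soc.} 22 (1947), 107--111.

\bibitem{VPR}
K. Verhetsel, J. Pellerin, and J.-F. Remacle. Finding hexahedrizations for small
quadrangulations of the sphere. \emph{ACM Trans. Graph.} 38(4) (2019).
arXiv:1904.11229.

\bibitem{YS}
S. Yamakawa and K. Shimada. HEXHOOP: modular templates for converting a hex-dominant
mesh to an all-hex mesh. \emph{Engineering with Computers} 18 (2002), 211--228.

\bibitem{Zie}
G. M. Ziegler. \emph{Lectures on Polytopes}. Springer, 1995.

\end{thebibliography}

\end{document}
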